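\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tV}{\widetilde{\mathcal V}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title[Values of the asymptotic reduced volume]{On the values of the asymptotic reduced volume and the Gaussian density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yokota's gap theorem says that $1$ is isolated among the asymptotic reduced volumes of ancient Ricci flows. We show that for Type I ancient solutions there are gaps near every number: in each dimension the possible values form a set of Hausdorff dimension zero. This follows from a Sard theorem for the Gaussian density of complete gradient shrinking Ricci solitons, compact or not, whose curvature is $O(r^\beta)$ for some $\beta<2$. We also prove that, under uniform bounds, the moduli space of these solitons is finite-dimensional. Nothing is assumed about the structure of their ends.
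\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g(\tau))$, $\tau\in[0,\infty)$, be a complete ancient solution of the Ricci flow with bounded curvature. We use backward time, so that $\partial_\tau g=2\Ric$. Perelman \cite{P} proved that the reduced volume
$$\tilde V_{(p,0)}(\tau)=\int_M(4\pi\tau)^{-n/2}e^{-\ell}\,d\mu_{g(\tau)}$$
is non-increasing, where $\ell$ is the reduced distance from $(p,0)$. Its limit $\tV(g)\in[0,1]$ as $\tau\to\infty$ is the \emph{asymptotic reduced volume}. Yokota showed that this limit does not depend on $p$ \cite{Y1}, and that it is also the limit of the local monotone quantity of Ecker, Knopf, Ni and Topping \cite{EKNT,Y2}.

The number $\tV(g)$ is the counterpart of the asymptotic volume ratio of a manifold with $\Ric\ge0$. That ratio takes every value in $[0,1]$. The Ricci flow is more rigid.

\begin{thm}[Yokota \cite{Y1}]\label{gap}
There is $\eps_n>0$ such that no ancient solution as above has $1-\eps_n<\tV(g)<1$.
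\end{thm}

This leads to the following question.
\begin{quotation}
\emph{Is the gap below $1$ special, or is the asymptotic reduced volume quantized throughout its range?}
\end{quotation}

We answer it for \emph{Type I} solutions, those with $|\Rm|\le\Lambda/\tau$ for some $\Lambda$. Let $\mathcal V(n,\Lambda)$ be the set of values $\tV(g)\ge1/\Lambda$ taken by $n$-dimensional solutions satisfying this bound.

\begin{thm}\label{ancient}
There is $C=C(n,\Lambda)$ such that, for $0<\eps<1/100$, the set $\mathcal V(n,\Lambda)$ can be covered by
$$\exp\bigl(C(\log\log\eps^{-1})^2\bigr)$$
intervals of length $\eps$. In particular, the asymptotic reduced volumes of all $n$-dimensional Type I ancient solutions form a set of Hausdorff dimension zero.
\end{thm}

Thus every short interval of length $\eps$ contains a gap of $\mathcal V(n,\Lambda)$ of length $\eps^{1+o(1)}$. Theorem \ref{ancient} comes from a result about complete gradient shrinking Ricci solitons, or \emph{shrinkers}, in which the curvature is allowed to be unbounded. Below, $r$ denotes the distance from a fixed point.

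\begin{thm}\label{shrinkers}
The Gaussian densities of all $n$-dimensional shrinkers with $|\Rm|=O(r^\beta)$ for some $\beta<2$ form a set of Hausdorff dimension zero.
\end{thm}

The exponent $2$ is a natural threshold, since the scalar curvature of every shrinker is $O(r^2)$. Corollary \ref{count} gives a quantitative statement, together with the finite-dimensionality of the moduli space.

The Gaussian density was introduced by Cao, Hamilton and Ilmanen \cite{CHI} to order the singularity models of the Ricci flow. Near a \emph{compact} shrinker the moduli space is finite-dimensional \cite{PS}, and the density is constant on it by the \L ojasiewicz--Simon inequality \cite{SW,Kr}. In the non-compact case, local results are known near particular models. These include Euclidean space (Theorem \ref{gap}, with recent developments in \cite{ChZ,WZ}) and cylinders \cite{LW2,CM}. For K\"ahler shrinkers there are algebraic methods \cite{SZ}. The compactness theory of \cite{HM,LLW} applies in general, but it does not limit the size of the set of densities. To our knowledge it was not known whether the densities of non-compact shrinkers with bounded curvature can fill an interval.

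Shrinkers are critical points of Perelman's entropy, so Theorem \ref{shrinkers} is a Sard theorem. Such theorems fail for general functionals in infinite dimensions \cite{Ku}. The obstacle to a finite-dimensional reduction here is that solutions of the linearized equation can be unbounded, as already happens on cylinders. Two shrinkers which are close on a large ball need not be close at infinity, and their ends are not classified.

We therefore reduce only on a ball of radius about $\sqrt S$, where $S$ is large. The reduction has a bounded number of parameters and an error $e^{-cS}$, and it is valid in a neighbourhood of size $e^{-o(S)}$. The difference between these two rates lets us cover the whole moduli space by $e^{o(S)}$ such neighbourhoods. In each of them we count almost critical values of a polynomial.

Three ideas are borrowed. Alternating an elliptic improvement with a parabolic extension goes back to Colding, Ilmanen and Minicozzi \cite{CIM}; see \cite{CM} for the Ricci flow and its gauge problem. Our extension step uses Kotschwar's energy method \cite{Ko}. The counting of almost critical values is due to Yomdin \cite{Yom}.

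We do not prove that the set of values is finite under uniform bounds, and we do not treat singular shrinkers; see Remark \ref{final}. Section 2 collects definitions and known facts. Section 3 states the main theorem and derives the results above from it. Section 4 contains its proof.

\section{Definitions}

A \emph{shrinker} is a connected complete Riemannian manifold $(M^n,g)$ with a function $f$ such that
\begin{equation}\label{sol}
\Ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f.
\end{equation}
The second equation fixes the additive constant in $f$. The \emph{Gaussian density} is
$$\Theta(M)=(4\pi)^{-n/2}\int_Me^{-f}d\mu .$$
We write $\Delta_f=\Delta-\nabla_{\nabla f}$ and $\Omega_S=\{f\le S\}$. Then $\Delta_ff=\frac n2-f$. Since $R\ge0$ \cite{Ch}, we also have $|\nabla f|^2\le f$.

Let $\varphi_t$, $t<1$, be the flow of $(1-t)^{-1}\nabla f$ with $\varphi_0=\mathrm{id}$. Then $g(t)=(1-t)\varphi_t^*g$ is a Ricci flow in forward time, and $u=(1-t)f\circ\varphi_t$ satisfies
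\begin{equation}\label{u}
\partial_tu=-(1-t)R_{g(t)}\le0,\qquad|\nabla u|^2_{g(t)}\le u .
\end{equation}

Ancient solutions are linked to shrinkers by the following known fact.

\begin{prop}[\cite{P,Y1,Na}]\label{asym}
If $g(\tau)$ is an ancient solution with $|\Rm|\le\Lambda/\tau$ and $\tV(g)>0$, then there is an $n$-dimensional shrinker with $|\Rm|\le\Lambda$ and Gaussian density $\tV(g)$.
\end{prop}

Indeed, $\tV(g)>0$ implies noncollapsing on all scales (\cite[\S7.3]{P}, \cite[\S3]{Y1}). By \cite{Na}, the manifolds $(M,\tau^{-1}g(\tau),p)$ then subconverge to a shrinker, the reduced distances converge to its normalized potential, and the reduced volumes converge to its density.

\begin{defi}
For $a\in[0,1)$ and $\Lambda\ge1$, let $\cS=\cS(n,a,\Lambda)$ be the class of $n$-dimensional shrinkers with
$$\Theta(M)\ge1/\Lambda,\qquad|\Rm|\le\Lambda(1+f)^a .$$
We put
$$m=m(S)=\int_1^S\sigma^{a-1}d\sigma .$$
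\end{defi}

We will use that $\log S\le m$, $S^a\le1+m$ and $m=o(S^{(1+a)/2})$, and that $m(2S)\le Cm(S)$ for $S\ge2$. From now on $C,c>0$ depend only on $n,a,\Lambda$ and on the number of derivatives involved. They may change from line to line.

\begin{prop}\label{basic}
Let $M\in\cS$, and let $p$ be a minimum point of $f$.
\begin{enumerate}
\item We have $f(p)\le n/2$ and $|2\sqrt f-d(p,\cdot)|\le C(n)$. For $S\ge1$ the volume of $\Omega_S$ is at most $C(n)S^{n/2}$. For $S\ge C$ the set $\Omega_S$ is connected.
\item We have $|\nabla^j\Rm|\le C(1+f)^{a(1+j/2)}$. A ball $B(x,r)$ with $r\le(1+f(x))^{-a/2}$ has volume at least $cr^n$.
\item Every sequence in $\cS$, pointed at minimum points, has a subsequence which converges smoothly together with the potentials.
\end{enumerate}
\end{prop}

\begin{proof}
The estimates in (1) are those of \cite{CZ,HM}. Connectedness holds because $|\nabla f|^2=f-R>0$ on $\{f\ge C\}$.

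For $t\le0$ we have $f\circ\varphi_t\le f$, hence $|\Rm_{g(t)}|\le\Lambda(1+f)^a$. Shi's local estimates \cite{Sh} give the first part of (2). The second part is the no local collapsing theorem of \cite{LW1}, whose constant depends only on $n$ and a lower bound for $\Theta$.

Part (3) follows from (1), (2) and Cheeger--Gromov compactness.
\end{proof}

By (2) and \eqref{sol}, the metric $\hat g=(1+f)g$ has bounded geometry of all orders, uniformly in $\cS$. All derivatives of $f$ of positive order are bounded with respect to $\hat g$. We denote by $\|\cdot\|_{j,S}$ the $C^{j,1/2}$ norm on $\Omega_S$ defined by $\hat g$. Passing between norms defined by $g$ and by $\hat g$ on $\Omega_S$ costs a factor $S^C\le e^{Cm}$.

Fix a smooth non-increasing function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. Put $\chi_S=\chi(f-S)$.

\begin{defi}
For $M\in\cS$, let $\cU(M;S,\delta)$ be the set of $(M',g',f')\in\cS$ for which there is a smooth embedding $\Phi:\Omega_S\to M'$ with
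$$\|\Phi^*g'-g\|_{10,S}+\|\Phi^*f'-f\|_{10,S}\le\delta .$$
\end{defi}

Objects belonging to $M'$ carry a prime. If $\Phi:\Omega_S\to M'$ is any embedding with $|\Phi^*f'-f|<1$, then
\begin{equation}\label{image}
\Phi(\Omega_s)\supset\Omega'_{s-1}\qquad(C\le s\le S).
\end{equation}
This is because $\Omega'_{s-1}$ is connected, contains $\Phi(p)$, and misses $\Phi(\partial\Omega_s)$.

Finally we need Yomdin's bound for almost critical values, with polynomial dependence on the degree.

\begin{lem}[cf.\ \cite{Yom}]\label{yomdin}
Let $q$ be a real polynomial on $\R^N$ of degree at most $d$, where $d\ge2$. Let $\gamma>0$ and $E=\{|x|\le1,\ |\nabla q|\le\gamma\}$. Then $q(E)$ can be covered by $d^{C(N)}$ intervals of length $\gamma$.
\end{lem}

\begin{proof}
For $t\in q(E)$, let $x(t)$ be the lexicographically smallest point of the compact set $E\cap q^{-1}(t)$. The graph of each coordinate $x_i(t)$ is defined by a first-order formula. The shape of this formula depends only on $N$, and its polynomials have degree at most $2d$.

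For a fixed number of variables, quantifier elimination and cylindrical decomposition have complexity polynomial in the degree \cite[Chapters 11, 14]{BPR}. Hence $q(E)$ is a union of $d^{C(N)}$ points and open intervals on which every $x_i$ is smooth and monotone. Over each interval the curve $x(t)$ has length at most $2N$. Since $t=q(x(t))$, the interval has length at most $2N\gamma$.
\end{proof}

\section{Main result}

The following theorem holds uniformly in the centre $M$, which is what allows it to be iterated.

\begin{thm}\label{main}
There are constants $K$, $S_*$ and $C_*$, depending only on $n,a,\Lambda$, with the following property. For $M\in\cS$ and $S\ge S_*$, put
$$\cU(M,S)=\cU(M;S,e^{-Km(S)}).$$
\begin{enumerate}
\item The densities of the shrinkers in $\cU(M,S)$ lie in a union of at most $S^{C_*}$ intervals of length $e^{-S/8}$.
\item The set $\cU(M,S)$ is covered by at most $e^{C_*m(S)}$ sets $\cU(M_i,2S)$ with $M_i\in\cS$.
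\end{enumerate}
\end{thm}

We first draw the consequences.

\begin{cor}\label{count}
There is $C=C(n,a,\Lambda)$ such that the following hold.
\begin{enumerate}
\item For $0<\eps<1/100$, the number of intervals of length $\eps$ needed to cover $\Theta(\cS)$ is at most
$$\exp\bigl(C(\log\eps^{-1})^a\bigr)\ \text{ if }a>0,\qquad\exp\bigl(C(\log\log\eps^{-1})^2\bigr)\ \text{ if }a=0 .$$
\item The moduli space $\cS$ has finite Minkowski dimension, in the following sense. For every $S$ and all sufficiently small $\delta$, it is covered by at most $\delta^{-C}$ sets $\cU(M_i;S,\delta)$.
\end{enumerate}
\end{cor}

\begin{proof}
Finitely many sets $\cU(M_i,S_*)$ cover $\cS$. Otherwise there would be a sequence with $M_j\notin\cU(M_i,S_*)$ for all $i<j$, contradicting Proposition \ref{basic}(3).

Let $S_j=2^jS_*$. By Theorem \ref{main}(2) and induction, $\cS$ is covered by
$$N_j\le C\exp\Bigl(C_*\sum_{i<j}m(S_i)\Bigr)$$
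sets $\cU(\,\cdot\,,S_j)$. The sum is at most $Cm(S_j)$ if $a>0$, and at most $C(\log S_j)^2$ if $a=0$.

For (1), take the first $j$ with $e^{-S_j/8}\le\eps$. Then $S_j\le C\log\eps^{-1}$, and Theorem \ref{main}(1) covers $\Theta(\cS)$ by $N_jS_j^{C_*}$ intervals.

For (2) we may enlarge the class and assume $a>0$. Take the first $j$ with $e^{-Km(S_j)}\le\delta$. For small $\delta$ we have $S_j\ge S$ and $N_j\le\delta^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ancient} and \ref{shrinkers}]
Both bounds in Corollary \ref{count}(1) are $\eps^{-o(1)}$, so $\Theta(\cS)$ has Hausdorff dimension zero. By Proposition \ref{basic}(1), a shrinker with $|\Rm|=O(r^\beta)$, $\beta<2$, lies in some $\cS(n,a,\Lambda)$ with $a$ rational and $\Lambda$ an integer. Taking the countable union proves Theorem \ref{shrinkers}.

Proposition \ref{asym} gives $\mathcal V(n,\Lambda)\subset\Theta(\cS(n,0,\Lambda))$. This proves the estimate in Theorem \ref{ancient}, and its last assertion follows by taking the union over integers $\Lambda$.
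\end{proof}

\begin{cor}
\begin{enumerate}
\item The densities of the tangent flows at all Type I singularities of Ricci flows on closed $n$-manifolds form a set of Hausdorff dimension zero.
\item So do the densities of all four-dimensional shrinkers with bounded scalar curvature.
\item Consider a family of shrinkers, each with $|\Rm|=O(r^\beta)$ for some $\beta<2$, which is connected in the pointed smooth topology of Proposition \ref{basic}(3). Then $\Theta$ is constant on the family.
\end{enumerate}
\end{cor}

\begin{proof}
The shrinkers in (1) and (2) have bounded curvature, by \cite{Na,EMT} and \cite{MW} respectively. In (3), the estimates with constant $C(n)$ in Proposition \ref{basic}(1) hold on all shrinkers and show that $\Theta$ is continuous. Its image is therefore an interval of Hausdorff dimension zero.
\end{proof}

\section{Proof}

Fix $M\in\cS$. We will choose a large constant $K$, then a larger constant $K'$, and finally $S_*$. The constants $C$ do not depend on $K$, $K'$ or $S$, and $S$ is always assumed large in terms of all the other constants. If $M$ is compact, then $\Omega_S=M$ and the cutoff functions $\chi_S$ below equal $1$.

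\subsection*{Step 1. Two linear operators}
We use
$$P=\Delta_f+\tfrac12\quad\text{on vector fields},\qquad L=\Delta_f+2\Rm\quad\text{on symmetric $2$-tensors},$$
with the sign convention $\Rm(g)=\Ric$. Let $(\cdot,\cdot)$ be the inner product of $L^2(e^{-f}d\mu)$.

\begin{lem}\label{linear}
There are at most $C$ smooth vector fields $e_i$, supported in $\Omega_C$ and uniformly bounded in every $C^j$, with the following property. If $Bv=\sum(v,e_i)e_i$, then $P-B$ has an inverse $G:L^2\to W^{1,2}$. For $\phi$ supported in the interior of $\Omega_S$,
\begin{align}
\|G\phi\|_{j+2,S}&\le e^{Cm}\|\phi\|_{j,S},\label{G1}\\
\|e^{-f/3}G\phi\|_{j+2,S}&\le S^C\|e^{-f/3}\phi\|_{j,S}.\label{G2}
\end{align}
The same holds for $L$, with tensors $\bar e_i$ and operators $\bar B$, $\bar G$.
\end{lem}

\begin{proof}
Both operators have the form $\Delta_f+V$ with $|V|\le V_0:=C_0(1+f)^a$, and the proof is the same. Integrals are taken against $e^{-f}d\mu$. Integration by parts gives
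$$\int\bigl(f-\tfrac n2\bigr)|v|^2=\int\langle\nabla f,\nabla|v|^2\rangle\le\frac12\int f|v|^2+2\int|\nabla v|^2 .$$
Thus $\int(f-n)|v|^2\le4\int|\nabla v|^2$. Since $a<1$, there is $S_0\le C$ such that $V_0+1\le(f-n)/8$ outside $\Omega_{S_0}$. It follows that
\begin{equation}\label{hardy}
\int(V_0+1)|v|^2\le\frac12\int|\nabla v|^2+C\int_{\Omega_{S_0}}|v|^2 .
\end{equation}

Cover $\Omega_{S_0}$ with bounded multiplicity by balls of a small fixed radius. Let the $e_i$ be large multiples of bump functions on these balls times the elements of local frames. By the Poincar\'e inequality on the balls, the last term of \eqref{hardy} is at most $\frac14\int|\nabla v|^2+\sum(v,e_i)^2$. Hence
$$-((P-B)v,v)\ge\frac14\int|\nabla v|^2+\int|v|^2 .$$
The Lax--Milgram theorem gives $G$, with $\|G\phi\|_{L^2}\le\|\phi\|_{L^2}$.

For the pointwise estimates let $w=e^{\beta(f)}$, where
$$\beta(s)=8(C_0+1)\,m(1+s)\qquad\text{or}\qquad\beta(s)=s/3 .$$
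In both cases $\beta$ is concave, $w\ge1$ and $\|w\|_{W^{1,2}}\le C$. Outside some $\Omega_{S_1}$, with $S_0\le S_1\le C$, we have
$$\Delta_fw\le\beta'(f)\bigl(\tfrac n2-f+\beta'(f)f\bigr)w\le-\tfrac14\beta'(f)f\,w\le-(V_0+1)w .$$
We may assume that $\Omega_{S_1}$ contains the supports of the $e_i$.

Suppose $|\phi|\le w$, and let $v=G\phi$. Then $\|v\|_{L^2}\le C$, so $|v|\le C$ on $\Omega_{S_1+1}$ by local elliptic estimates. Outside $\Omega_{S_1}$, Kato's inequality gives $(\Delta_f+V_0)|v|\ge-w$. For large $C$, the function $(|v|-Cw)_+$ is therefore a $W^{1,2}$ subsolution of $\Delta_f+V_0$ which vanishes on $\Omega_{S_1+1}$. Testing with this function and using \eqref{hardy} shows that it is zero. So $|v|\le Cw$.

The operator $(1+f)^{-1}P$ is uniformly elliptic, with uniformly smooth coefficients, in the charts of $\hat g$. Interior Schauder estimates now give \eqref{G1} and \eqref{G2}.
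\end{proof}

\subsection*{Step 2. A gauge with finitely many parameters}
For a small symmetric tensor $h$ and a vector $z=(z_i)$, define $g_h=g+h$ and
$$W(h)^k=g_h^{ij}\bigl(\Gamma(g)^k_{ij}-\Gamma(g_h)^k_{ij}\bigr),\qquad X(h,z)=\nabla f+W(h)+\sum z_ie_i .$$
Here $\nabla f$ is the gradient for $g$.

\begin{lem}\label{gauge}
Let $K\ge C$ and $M'\in\cU(M,S)$. There are a smooth embedding $\Psi:\Omega_{S-2}\to M'$ and a vector $z$ such that $h=\Psi^*g'-g$ and $f_1=\Psi^*f'$ satisfy
\begin{gather}
\nabla^{g_h}f_1=X(h,z),\label{gaugeeq}\\
|z|+\|h\|_{4,S-2}+\|f_1-f\|_{4,S-2}\le e^{(C-K)m}.\label{small}
\end{gather}
\end{lem}

\begin{proof}
Let $\delta=e^{-Km}$, and let $\Phi$ be the embedding in the definition of $\cU(M,S)$. If $\|Y\|_{5,S}\le S^{-C}$, then $E_Y(x)=\exp_xY(x)$ embeds $\Omega_{S-1}$ into $\Omega_S$. Let $(g_Y,f_Y)$ be the pull-back of $(g',f')$ by $\Phi\circ E_Y$, and put
$$\Xi(Y)=\nabla^{g_Y}f_Y-\nabla f-W(g_Y-g).$$

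At the pair $(g,f)$, the variation of this expression in a direction $(k,\phi)$ is
$$\nabla\phi-k(\nabla f)+\dv k-\tfrac12\nabla\tr k .$$
For $k=\mathcal L_Yg$ and $\phi=Yf$ this equals
$$\Delta Y-\nabla_{\nabla f}Y+(\Ric+\nabla^2f)(Y)=PY .$$

In charts, $\Xi(Y)$ is a smooth function of the $2$-jet of $Y$ and of the $1$-jets of $\Phi^*g'$ and $\Phi^*f'$ at $E_Y(x)$. So $\cN(Y)=\Xi(Y)-PY$ satisfies $\|\cN(0)\|_{3,S-1}\le S^C\delta$. On the ball $\|Y\|_{5,S}\le\sigma\le S^{-C}$ it also satisfies
$$\|\cN(Y_1)-\cN(Y_2)\|_{3,S-1}\le S^C(\delta+\sigma)\|Y_1-Y_2\|_{5,S}.$$
By \eqref{G1}, the map $Y\mapsto-G(\chi_{S-1}\cN(Y))$ is a contraction of the ball of radius $\sigma=e^{Cm}\delta$, once $K$ is large.

Its fixed point satisfies $\Xi(Y)=BY$ on $\Omega_{S-2}$, and is smooth there by elliptic regularity. Take $\Psi=\Phi\circ E_Y$ and $z_i=(Y,e_i)$.
\end{proof}

\subsection*{Step 3. The finite-dimensional reduction}
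Define
\begin{align*}
\mathcal E(h,z)&=g_h-2\Ric(g_h)-\mathcal L_{X(h,z)}g_h,\\
F(h,z)&=R(g_h)+|X(h,z)|^2_{g_h}.
\end{align*}
By \eqref{sol} and \eqref{gaugeeq}, the pair $(h,z)$ of Lemma \ref{gauge} satisfies
\begin{equation}\label{true}
\mathcal E(h,z)=0,\qquad F(h,z)=f_1 .
\end{equation}
The first equation is a quasilinear elliptic system with principal part $g_h^{ij}\nabla_i\nabla_jh$, by DeTurck's computation. So \eqref{small} and Schauder estimates give, for each $j$,
\begin{equation}\label{higher}
\|h\|_{j,S-3}+\|f_1\|_{j,S-3}\le S^{C}.
\end{equation}

Let $\Delta_L$ be the Lichnerowicz Laplacian. The linearization of $\mathcal E$ in $h$ at the origin is $\Delta_Lh+h-\mathcal L_{\nabla f}h$, which equals $Lh$ by \eqref{sol}. Thus
$$\mathcal E(h,z)=Lh-\sum z_i\mathcal L_{e_i}g+\cQ(h,z).$$
Here $\cQ$ is rational in $z$ and the $2$-jet of $h$, and vanishes to second order at the origin. In particular, it extends holomorphically to small complex $(h,z)$. If $|z|$, $\|h_1\|_{4,S}$ and $\|h_2\|_{4,S}$ are at most $\sigma\le S^{-C}$, then $\|\cQ(h_1,z)\|_{2,S}\le S^C\sigma^2$ and
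\begin{equation}\label{Q}
\|w(\cQ(h_1,z)-\cQ(h_2,z))\|_{2,S}\le S^C\sigma\|w(h_1-h_2)\|_{4,S}
\end{equation}
for both $w=1$ and $w=e^{-f/3}$.

For a complex parameter $\alpha=(z,b)\in\mathbb C^N$, where $N\le C$ is the total number of the $e_i$ and $\bar e_i$, consider the equation
\begin{equation}\label{fixed}
h=\bar G\Bigl(\sum z_i\mathcal L_{e_i}g-\sum b_i\bar e_i-\chi_{S-3}\cQ(h,z)\Bigr).
\end{equation}
By \eqref{G1} and \eqref{Q}, there is a constant $C_1$ with the following property. If $C_2$ is large, $\varrho=e^{-C_2m}$ and $|\alpha|<2\varrho$, then the right side of \eqref{fixed} is a contraction of the ball $\|h\|_{4,S}\le e^{C_1m}\varrho$.

The fixed point $h_\alpha$ is holomorphic in $\alpha$ and real for real $\alpha$. Cauchy's estimate gives
\begin{equation}\label{lip}
\|\partial_\alpha h_\alpha\|_{4,S}\le e^{Cm}\qquad(|\alpha|\le\varrho).
\end{equation}
The constant $C_2$ does not depend on $K$. We take it so large that $e^{C_1m}\varrho$ is below the finitely many thresholds $S^{-C}$ used in this step and the next.

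To each $M'\in\cU(M,S)$ we assign a pair $(h,z)$ from Lemma \ref{gauge} and the real parameter
$$\alpha(M')=(z,b),\qquad b_i=(h,\bar e_i).$$
We now fix $K$ so large that \eqref{small} implies $|\alpha(M')|\le\varrho/2$ and $\|\chi_{S-2}h\|_{4,S}\le\varrho$.

\begin{lem}\label{approx}
With $\alpha=\alpha(M')$, we have $\|h-h_\alpha\|_{4,S/2}\le S^Ce^{-S/6}$.
\end{lem}

\begin{proof}
Let $\tilde h=\chi_{S-2}h$. By \eqref{true},
$$(L-\bar B)\tilde h=\sum z_i\mathcal L_{e_i}g-\sum b_i\bar e_i-\chi_{S-3}\cQ(\tilde h,z)+\mathcal R,$$
where $\mathcal R$ is supported in $\{S-4\le f\le S-2\}$ and $\|\mathcal R\|_{2,S}\le1$. Apply $\bar G$ and subtract \eqref{fixed}. Then \eqref{G2} and \eqref{Q} give
$$\|e^{-f/3}(\tilde h-h_\alpha)\|_{4,S}\le\tfrac12\|e^{-f/3}(\tilde h-h_\alpha)\|_{4,S}+S^Ce^{-S/3}.$$
Absorb the first term on the right, and restrict to $\Omega_{S/2}$.
\end{proof}

\subsection*{Step 4. Proof of Theorem \ref{main}(1)}
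Consider the functional
$$(g,F)\longmapsto(4\pi)^{-n/2}\int\bigl(R+|\nabla F|^2+F+1-n\bigr)e^{-F}d\mu .$$
By Perelman's formula \cite[\S1]{P}, its variation in a compactly supported direction $(k,\phi)$ is $(4\pi)^{-n/2}$ times
\begin{multline*}
\int\Bigl[-\bigl\langle k,\Ric+\nabla^2F-\tfrac12g\bigr\rangle\\
+\bigl(\tfrac12\tr k-\phi\bigr)\bigl(2\Delta F-|\nabla F|^2+R+F-n\bigr)\Bigr]e^{-F}d\mu .
\end{multline*}
This vanishes on a shrinker. The value of the functional on a shrinker is $\Theta$, because $\int(f-\frac n2)e^{-f}d\mu=0$.

Let $\mathcal A(h,z)$ be this functional evaluated at $(g_h,F(h,z))$, with the cutoff $\chi_{S/2}$ inserted in the integral. Then $\mathcal A$ is holomorphic and bounded by $S^C$ on the complex ball $\|h\|_{4,S/2}+|z|\le S^{-C}$.

Take the pair $(h,z)$ assigned to $M'\in\cU(M,S)$. By \eqref{true}, \eqref{image} and Proposition \ref{basic}(1),
$$|\mathcal A(h,z)-\Theta(M')|\le S^Ce^{-S/2}.$$
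In the first variation of $\mathcal A$ at $(h,z)$, only terms containing derivatives of $\chi_{S/2}$ survive. On their support $e^{-f_1}\le Ce^{-S/2}$. Hence also
$$\|d\mathcal A(h,z)\|\le S^Ce^{-S/2}.$$

Now put $\mathcal B(\alpha)=\mathcal A(h_\alpha,z)$ for $\alpha=(z,b)$. Combine the last two estimates with Lemma \ref{approx}, Cauchy's estimates for $\mathcal A$, and \eqref{lip}. Since $m=o(S)$, we obtain
\begin{equation}\label{crit}
|\mathcal B(\alpha)-\Theta(M')|+|\nabla\mathcal B(\alpha)|\le e^{Cm}e^{-S/6}\le e^{-S/7}\quad\text{at }\alpha=\alpha(M').
\end{equation}

The function $\mathcal B$ is holomorphic and bounded by $S^C$ on $\{|\alpha|<2\varrho\}$. Let $q$ be its Taylor polynomial at $0$ of degree $d=\lceil S\rceil$, which has real coefficients. On $\{|\alpha|\le\varrho/2\}$,
$$|\mathcal B-q|+|\nabla\mathcal B-\nabla q|\le S^C\varrho^{-1}2^{-d}\le e^{-S/7}.$$
By \eqref{crit}, $\Theta(M')$ lies within $2e^{-S/7}$ of the set
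$$q\bigl(\{\alpha\in\R^N:|\alpha|\le1,\ |\nabla q(\alpha)|\le2e^{-S/7}\}\bigr).$$
The polynomial $q$ does not depend on $M'$. So Lemma \ref{yomdin} covers all these densities by $S^C$ intervals of length $6e^{-S/7}\le e^{-S/8}$. This proves (1).

\subsection*{Step 5. Extension to a larger region}
Put $J=2n+24$.

\begin{lem}\label{extend}
Let $K'\ge C$, and let $S$ be large in terms of $K'$. Suppose that $M,M'\in\cS$ and that $\Phi:\Omega_{S/3}\to M'$ is a smooth embedding with
$$\|\Phi^*g'-g\|_{J+2,S/3}+\|\Phi^*f'-f\|_{J+2,S/3}\le\delta:=e^{-K'm}.$$
Then $M'\in\cU(M;2S,e^{Cm}\delta)$.
\end{lem}

\begin{proof}
We compare the Ricci flows of the two shrinkers for $0\le t\le t_1=19/20$, using the fixed map $\Phi$. Put $\lambda=S^a$ and $T=\lambda t_1\le 1+m$. On $\Omega_{S/3}\times[0,T]$ consider the rescaled flows
$$\gamma(s)=\lambda\,g(s/\lambda),\qquad\gamma'(s)=\lambda\,\Phi^*g'(s/\lambda).$$
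By \eqref{u}, we have $f\circ\varphi_t\le20f$, and likewise for $M'$. So Proposition \ref{basic} shows that both flows have uniformly bounded curvature and curvature derivatives, and are uniformly noncollapsed at unit scale. The $\gamma$-volume of $\Omega_{S/3}$ is at most $S^{C_3-1}$ for a constant $C_3$.

Let $k$, $A$ and $\Sigma$ be the differences of the metrics, the connections and the $(1,3)$ curvature tensors of $\gamma'$ and $\gamma$. With norms and derivatives taken for $\gamma(s)$, set
$$\cD=\sum_{i\le J}\bigl(|\nabla^ik|^2+|\nabla^iA|^2+|\nabla^i\Sigma|^2\bigr),\qquad\cD_0=|k|+\sum_{i\le J/2}|\nabla^iA| .$$

\emph{The differential inequalities.} By \cite{Ko}, the tensors $k,A,\Sigma$ satisfy
\begin{gather*}
\partial_sk=O(\Sigma),\qquad\partial_sA=O(k,A,\nabla\Sigma),\\
(\partial_s-\Delta)\Sigma=\dv U+O(k,A,\Sigma),\qquad U=O(k,A).
\end{gather*}
Here $O(\cdots)$ denotes an expression linear in the listed tensors. Its coefficients are built from the two metrics, their inverses, their curvatures and the first derivatives of these curvatures.

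Differentiate this system $i\le J$ times. Derivatives of the coefficients are bounded tensors times products of derivatives of $A$. In each product at most one factor carries more than $J/2$ derivatives. So wherever $\cD_0\le\frac12$ we have
\begin{gather*}
|\partial_s\nabla^ik|+|\partial_s\nabla^iA|\le C\bigl(\cD^{1/2}+|\nabla^{i+1}\Sigma|\bigr),\\
|(\partial_s-\Delta)\nabla^i\Sigma-\dv U_i|+|U_i|\le C\cD^{1/2}
\end{gather*}
for suitable tensors $U_i$. Integrate by parts and absorb the terms $|\nabla^{i+1}\Sigma|^2$. For a Lipschitz function $\phi\ge0$ with compact support in $\{\cD_0\le\frac12\}$, this gives
\begin{equation}\label{energy}
\frac d{ds}\int\cD\phi^2d\mu_\gamma\le\int\cD\bigl(C_4\phi^2+C_4|\nabla\phi|^2+2\phi\,\partial_s\phi\bigr)d\mu_\gamma .
\end{equation}

We also need a cruder fact. The time derivatives of each metric, connection and curvature tensor are tensors with bounded covariant derivatives for their own flow. Hence $|\partial_s\cD_0|\le C$ and $|\partial_s\cD|\le C(1+\cD)$ wherever $\cD_0\le\frac12$. So there is $c_0>0$ such that, if $\cD_0(x,s)\le\frac14$, then
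\begin{equation}\label{short}
\cD_0(x,s')\le\tfrac12,\quad\cD(x,s')\le C(1+\cD(x,s))\qquad(s\le s'\le s+2c_0).
\end{equation}

\emph{The weight.} With $u$ as in \eqref{u}, put
$$v=S^{(1-a)/4},\qquad\rho=2\sqrt{\lambda(1+u)}+vs-\sqrt{\lambda S}.$$
From \eqref{u} and the curvature bound we get
$$|\nabla\rho|_\gamma\le1,\qquad\partial_s\rho\ge v-C,\qquad f-CS^a\le u\le f .$$
In particular $\rho>0$ near $\partial\Omega_{S/3}$. Note also that $vT=o(\sqrt{\lambda S})$. Define
$$\zeta=\min\bigl\{e^{-\rho},\ \delta^{-1}e^{-2C_4s}\bigr\},\qquad\phi=\zeta\,\chi(\rho).$$
Then $|\nabla\zeta|\le\zeta$ and $\partial_s\phi\le-2C_4\phi$.

Call a time \emph{good} if, at that time,
$$\cD_0\le\tfrac12\ \text{ on }\{\rho\le0\}\qquad\text{and}\qquad\int_{\{\rho\le0\}}\cD\,d\mu_\gamma\le S^{C_3}.$$
Initially $\cD\le S^C\delta^2$. By \eqref{short}, all times in $[0,2c_0]$ are good.

Suppose that all times in $[0,s]$ are good. In \eqref{energy} the term $2\phi\,\partial_s\phi$ absorbs everything except the contribution of $\chi'(\rho)$. On the support of that contribution $\zeta\le e$. Since $\int\cD\phi^2d\mu_\gamma\le S^C$ initially, at time $s$ we have
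\begin{equation}\label{weighted}
\int_{\{\rho\le-1\}}\cD\,\zeta^2\,d\mu_\gamma\le S^C .
\end{equation}
For large $K'$ and $S$ it follows that
$$\int_{\{\rho\le-\sqrt v\}}\cD\,d\mu_\gamma\le S^C\max\bigl\{e^{-2\sqrt v},\ e^{Cm}\delta^2\bigr\}\le S^{-1}.$$
By the Sobolev inequality on unit balls, $\cD_0\le\frac14$ on $\{\rho\le-2\sqrt v\}$ at time $s$.

A point with $\rho\le0$ at some time in $[s+c_0,s+2c_0]$ has $\rho\le-c_0(v-C)\le-2\sqrt v$ at time $s$. So \eqref{short} shows that all those times are good. By induction every time in $[0,T]$ is good, and \eqref{weighted} holds throughout.

\emph{Conclusion.} On $\Omega_{S/9}$ we have $\rho\le-\frac3{10}\sqrt{\lambda S}$ at all times. Since $m=o(\sqrt{\lambda S})$, the weight $\zeta$ equals $\delta^{-1}e^{-2C_4s}$ on the unit neighbourhood of this set. Therefore \eqref{weighted} and the Sobolev inequality bound the first twelve derivatives of $k$ and $\Sigma$ on $\Omega_{S/9}\times[0,T]$ by $e^{Cm}\delta$.

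By \eqref{u}, the difference $\Phi^*u'-u$ evolves by a multiple of the difference of the scalar curvatures. Gronwall's inequality gives the same bound for its first eleven derivatives.

If $y\in\Omega_{2S}$ and $x=\varphi_{t_1}^{-1}(y)$, then $u(x,t_1)\le S/10$ and $f(x)\le f(y)$. Hence $f(x)\le S/10+CS^a\le S/9$. So
$$\Phi_1=\varphi'_{t_1}\circ\Phi\circ\varphi_{t_1}^{-1}$$
is an embedding of $\Omega_{2S}$ into $M'$. Up to the factors $20/\lambda$ and $20$, the differences $\Phi_1^*g'-g$ and $\Phi_1^*f'-f$ are the push-forwards by $\varphi_{t_1}$ of $k$ and $\Phi^*u'-u$ at the final time. The lemma follows.
\end{proof}

\subsection*{Step 6. Proof of Theorem \ref{main}(2)}
Divide the ball $\{|\alpha|\le\varrho/2\}\subset\R^N$ into at most $e^{CK'm}$ pieces of diameter at most $e^{-3K'm}$. Let $M',M''\in\cU(M,S)$ have their parameters in the same piece. Denote their data from Lemma \ref{gauge} by $(\Psi',h',z')$ and $(\Psi'',h'',z'')$. By Lemma \ref{approx} and \eqref{lip},
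$$|z'-z''|+\|h'-h''\|_{4,S/2}\le e^{(C-3K')m}.$$
Interpolation with \eqref{higher} gives
$$\|h'-h''\|_{J+4,S/2-1}\le e^{(C-3K'/2)m}.$$
By \eqref{true}, the two pulled-back potentials are $F(h',z')$ and $F(h'',z'')$. Their difference therefore obeys the same bound in $\|\cdot\|_{J+2,S/2-1}$.

By \eqref{image}, the map $\Psi''\circ(\Psi')^{-1}$ is defined on $\Omega'_{S/3}$. By \eqref{small} and \eqref{higher}, converting the norms of $M$ into those of $M'$ costs a factor $S^C$. For large $K'$ this map therefore satisfies the hypothesis of Lemma \ref{extend}, and
$$M''\in\cU\bigl(M';2S,e^{(C-K')m(S)}\bigr).$$
Fix $K'$ so large that $(K'-C)m(S)\ge Km(2S)$ for all $S\ge2$, and then fix $S_*$. We obtain $M''\in\cU(M',2S)$.

Choose one shrinker $M'$ for each piece which contains a parameter. The sets $\cU(M',2S)$ then cover $\cU(M,S)$, and there are at most $e^{CK'm}$ of them. This completes the proof of Theorem \ref{main}. \qed

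\begin{rem}\label{final}
\begin{enumerate}
\item We have not shown that $\Theta(\cS)$ is finite, or even countable. The function $\mathcal B$ is analytic only on a ball whose radius tends to zero as the accuracy improves. So the \L ojasiewicz inequality, which gives finiteness for compact shrinkers, does not pass to the limit.
\item The hypothesis $a<1$ enters through \eqref{hardy}, which bounds the number of parameters, and through $m(S)=o(S)$. Shrinkers with exactly quadratic or faster curvature growth are not covered. Neither are the singular shrinkers that can occur as blow-downs of ancient solutions which are not of Type I.
\end{enumerate}
\end{rem}

\end{document}
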